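\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pit}{\mathsf{PIT}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pack}{\operatorname{pack}}

\title{Standard Cryptography Rules Out Natural Proofs\\ of the Lower Bounds Behind PIT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

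\begin{abstract}
In characteristic zero, arithmetic circuits have explicit polynomial-size hitting sets if and only if some explicit polynomial of degree $D$ in constantly many variables requires size $D^{\Omega(1)}$. Most known lower bounds are \emph{algebraically natural}: they give an efficiently computable polynomial that vanishes on the coefficients of every easy polynomial. It has been open whether any standard assumption prevents natural proofs of superpolynomial lower bounds for general arithmetic circuits.

We prove such a barrier for polynomials in few variables. If there are pseudorandom functions in $\NC^1$, then the lower bound above has no natural proof. If they are subexponentially secure, then natural proofs cannot go beyond size $(\log D)^{O(1)}$ for univariate polynomials, and cannot rule out size $\poly(d)$ for polynomials of degree $d$ in up to $\log d/\log\log d$ variables. Generators in $\NC^0$ extend this to $\log d$ variables. The results hold over finite fields, over $\Q$ for proofs with constants of polynomial bit length, and over $\mathbb{C}$ under GRH. We also show, unconditionally, that the constant-variate barrier is \emph{equivalent} to the existence of cryptographic hitting-set generators whose stretch is large compared with their degree. The multilinear case remains open.

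The main tool is a small circuit with a parameter $\eps$ in which the lowest-order terms of the coefficients list the values of any prescribed low-degree computation.
\end{abstract}

\section{Introduction}

Polynomial identity testing ($\pit$) asks whether a given arithmetic circuit of polynomial size and degree computes zero. Evaluating at a random point solves it. Solving it deterministically in polynomial time is a basic open problem, and it is closely tied to proving lower bounds.

\subsection{The question of proving the lower bounds behind PIT}

Starting with Kabanets and Impagliazzo \cite{KI04}, much work has gone into identifying the lower bounds that $\pit$ needs. Andrews, Kush and Tell \cite{AKT25} study this for white-box algorithms, and obtain nearly matching necessary and sufficient conditions in terms of uniform arithmetic networks. Their algorithm in characteristic zero feeds constant-variate polynomials to the generator of Guo, Kumar, Saptharishi and Solomon \cite{GKSS22}.

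For black-box algorithms in characteristic zero, the needed lower bound is known exactly. Explicit polynomial-size hitting sets exist if and only if, for some constants $k$ and $\delta>0$, an explicit $k$-variate polynomial of degree $D$ requires size $D^\delta$. Necessity is from \cite{HS80,Agr05}, and sufficiency is from \cite{GKSS22}. It remains to understand how such a bound could be proved.

Most lower bounds in algebraic complexity, including those that use partial derivatives and other rank measures, exhibit a nonzero polynomial that vanishes on the coefficient vectors of all easy polynomials \cite{Gro15}. When this polynomial is efficiently computable, the proof is called \emph{algebraically natural} \cite{FSV18,GKSS17}. For Boolean circuits, Razborov and Rudich \cite{RR97} showed that standard cryptographic assumptions exclude natural proofs. The algebraic counterpart was requested by Aaronson and Drucker \cite{AD08}.

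\begin{problem}\label{prob:main}
Does a standard assumption rule out algebraic natural proofs of strong lower bounds for general arithmetic circuits? In particular, does one rule out natural proofs of the lower bounds that yield polynomial-time $\pit$?
\end{problem}

Forbes, Shpilka and Volk \cite{FSV18} and Grochow, Kumar, Saks and Saraf \cite{GKSS17} showed that a barrier is the same thing as a \emph{succinct} derandomization of $\pit$, that is, a hitting set made of coefficient vectors of easy polynomials. Such hitting sets were constructed in \cite{FSV18} against restricted classes of tests. Kumar, Ramya, Saptharishi and Tengse \cite{KRST22} proved that $\mathsf{VNP}$ has no efficient equations if the permanent is exponentially hard. Their argument needs exponential sums and does not apply to small circuits. In the other direction, efficient equations do exist for easy polynomials with small integer coefficients \cite{CKRST20}.

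Other barriers concern rank methods \cite{EGOW18}, or the task of cutting out an entire variety \cite{BIJL18}. Trapdoored matrices \cite{VZ25,BN25} give cryptographic evidence against natural proofs for linear maps, where the gap is between near-linear and quadratic size. The absence of a convincing assumption that handles general circuits was noted again recently in \cite{GGLST26}.

\paragraph{Our contributions.} We answer Problem~\ref{prob:main} positively when the number of variables is at most logarithmic in the circuit size. This range includes the constant-variate lower bounds that characterize black-box $\pit$. Our main assumption, pseudorandom functions in $\NC^1$, is the one behind the Razborov--Rudich barrier for Boolean formulas. To our knowledge, this is the first barrier to natural proofs of superpolynomial lower bounds for general arithmetic circuits that rests on a standard assumption.

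\subsection{Equations for small circuits}\label{sec:equations}

\paragraph{Equations.} Let $\F$ be a field with algebraic closure $\K$. Let $\cC(k,D,s)$ be the set of polynomials in $\K[x_1,\dots,x_k]$ that have individual degree at most $D$ and circuits of size at most $s$. Such a polynomial has
\[ N=(D+1)^k \]
coefficients, and $N$ keeps this meaning throughout. A \emph{$\sigma$-equation} for $\cC(k,D,s)$ is a nonzero $N$-variate polynomial over $\F$, of degree and circuit size at most $\sigma$, that vanishes on the coefficient vector of every member of the class. A \emph{natural proof} is an $N^{O(1)}$-equation.

\paragraph{Constants.} To break a Boolean primitive we must evaluate an equation with a Boolean circuit. For this reason the cryptographic results assume that $\F$ is \emph{admissible}, meaning that it is one of the following:
\begin{enumerate}
\item a fixed finite field;
\item $\Q$, where the constants in the circuit of a $\sigma$-equation must have bit length at most $\sigma$;
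\item $\mathbb{C}$ with arbitrary constants, assuming the generalized Riemann hypothesis (GRH).
\end{enumerate}

\subsection{Result statements}

\begin{theorem}[the barrier; informal, see Theorem~\ref{thm:prf}]\label{int:prf}
Suppose that there are pseudorandom functions in $\NC^1$. Then for all constants $k$ and $\delta>0$, there is no natural proof against $\cC(k,D,D^\delta)$. If they are subexponentially secure, then there is none against $\cC(k,D,(\log N)^{O(k)})$, even when $k$ grows.
\end{theorem}

Such functions follow from the decisional Diffie--Hellman assumption or the hardness of factoring \cite{NR04}, and from Ring-LWE \cite{BPR12}. See \cite{DJK26} for recent constructions from LWE, LPN and CDH. For $k=1$, the second part says that natural proofs can improve the trivial degree bound of $\log D$ by at most a polynomial.

Local generators give a better dependence on the number of variables.

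\begin{theorem}[more variables; informal, see Theorem~\ref{thm:prg}]
Suppose that there is a pseudorandom generator in $\NC^0$ with polynomial stretch. Then for every $\delta>0$ there is a \emph{constant} $D$ such that there is no natural proof against $\cC(k,D,N^\delta)$ as $k\to\infty$. If the generator is subexponentially secure, then there is none against $\cC(k,D,(2^k\log N)^{O(1)})$, for any $k$ and $D$.
\end{theorem}

The question posed in \cite{FSV18} concerns $k$-variate polynomials of total degree $d$ and circuits of size $\poly(k,d)$. With subexponential security, the two theorems show that no natural proof exists there for $k\le\log d/\log\log d$ and for $k\le\log d$, respectively (Corollary~\ref{cor:total}).

Our third result needs no assumption, and shows that some form of low-degree cryptography is also necessary for the barrier. A \emph{cryptographic} hitting-set generator is a polynomial map of fixed polynomial size that hits circuits of every polynomial size and degree (cf.\ \cite{And25}).

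\begin{theorem}[an equivalence; informal, see Theorem~\ref{thm:equiv}]
Over any algebraically closed field, the following are equivalent.
\begin{enumerate}
\item For all constants $k$ and $\delta>0$, there is no natural proof against $\cC(k,D,D^\delta)$.
\item For every constant $K$, there is a cryptographic hitting-set generator of some degree $\Delta$ that stretches its seed by a factor of at least $(2\Delta+1)^K$.
\end{enumerate}
\end{theorem}

The proof shows, for example, that a natural proof of a $D^{\delta}$ lower bound for univariate polynomials would give polynomial-size equations for $n\times n\times n$ tensors of rank $n^2/15$ (Corollary~\ref{cor:tensor}). Rank methods stop at rank $O(n)$ \cite{EGOW18}.

\paragraph{Scope.} Our circuits have size at least $2^{\Omega(k)}$. Hence we obtain no barrier for multilinear polynomials, or for $k$ variables and degree $k$, and we do not resolve Problem~\ref{prob:main} in those regimes. The results also do not exclude non-natural proofs, or the route through uniform lower bounds proposed in \cite{AKT25}.

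\paragraph{Organization.} Section~\ref{sec:overview} sketches the argument and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:sim} contains the construction. Section~\ref{sec:dist} turns equations into attacks, Section~\ref{sec:main} derives the main results, and Section~\ref{sec:open} lists open problems.

\section{Technical overview}\label{sec:overview}

The direct approach is to choose a pseudorandom function $\varphi$ and show that $\sum_e\varphi(e)x^e$ has a small circuit. The difficulty is that computing $\varphi$ requires multiplying tables entry by entry, whereas a circuit convolves their entries. Composing a generator with itself, as in the tree of Goldreich, Goldwasser and Micali \cite{GGM86}, also makes the degree grow rapidly (see the discussion in \cite{AD08,FS13}).

\paragraph{The motivating idea.} We control only the \emph{lowest-order term} of each coefficient. With an extra parameter $\eps$, we build an easy polynomial
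\begin{equation}\label{eq:goal}
 f=\sum_e \eps^{e^2}\bigl(\varphi(e)+O(\eps)\bigr)x^e .
\end{equation}
The higher-order terms may reveal the key, but this does no harm. If an equation $A$ vanishes on $f$ for all $\eps\neq0$, then its initial form with respect to the weights $e^2$ vanishes on the table of $\varphi$. The initial form is nonzero, and it has a small circuit because the weights and the degree of $A$ are polynomially bounded. Hence it distinguishes $\varphi$ from a random table.

\subsection{Warming up: one variable and quadratic maps}

Suppose that three polynomials have coefficients of order $\eps^{3a^2}$ at $x^a$. In their product, consider a choice of exponents with $a_1+a_2+a_3=e$. It contributes a term of order
\[ 3(a_1^2+a_2^2+a_3^2)=e^2+\sum_{i<j}(a_i-a_j)^2 . \]
When $e=3a$, the unique lowest-order choice is $(a,a,a)$. So at these positions convolution acts as entrywise multiplication.

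To reach the positions $3a+b$ with $b=\pm1$, we store every table as three polynomials, one for each residue of the exponent modulo $3$. We take two factors from class $r$ and one from class $r+b$. The order is then at least $e^2+2$, with equality only for the choice $(a,a,a+b)$. For the third factor we use the all-ones table, and then we divide by $\eps^2$. In this way we can pass from a vector-valued table $\psi$ to the table
\[ \psi'(3a+b)=Q_b(\psi(a)),\qquad b\in\{-1,0,1\}, \]
for any three quadratic maps $Q_b$, at an \emph{additive} cost in size. The degree triples, but so does the number of entries that we control. After $O(\log D)$ steps we control every coefficient.

\subsection{Higher degree and more variables}

With $L=2\Delta+1$ factors, the same step applies maps of degree $\Delta+1$. In $k$ variables it has $(3L)^k$ cases, which explains the dependence on $k$. For a pseudorandom function, we use cheap steps to record the digits of $e$, and one final step to evaluate a formula on them. For a generator, every step applies the generator, and the table is a GGM tree.

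The tree and its hybrid argument are from \cite{GGM86}, and the use of a natural property as a distinguisher is from \cite{RR97}. Passing to initial forms is a standard device. The product rule above resembles the classical multiplication formulas for theta series. Hrube\v{s} and Yehudayoff \cite{HY21} showed that small circuits of high degree can have Newton polytopes whose planar shadows have exponentially many vertices. Our addition is to make every coefficient dominant for some scaling of the variables, and to run an arbitrary low-degree computation on the dominant terms.

\section{Preliminaries}\label{sec:prelim}

Circuits have fan-in two, and their size is the number of gates, including leaves and outputs. We write $[a,b]$ for an interval of integers and $\|\cdot\|$ for the Euclidean norm. Logarithms are to base two. An \emph{annihilator} of a polynomial map $G$ is a nonzero polynomial $A$ with $A\circ G=0$.

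\subsection{Standard results}

By the Schwartz--Zippel lemma, a nonzero polynomial of degree $\sigma$ vanishes on at most a $\sigma/|Y|$ fraction of $Y^N$, for any finite set $Y$. By Horner's rule, every $k$-variate polynomial of individual degree $D$ has size $O(N)$.

\begin{fact}[homogenization]\label{fact:hom}
Fix a circuit of size $S$ and a subset of its variables. The homogeneous components of degrees $0,\dots,d$ of all its gates, with respect to those variables, have a circuit of size $O(S(d+1)^2)$ that uses only the original constants and $0,1$. The $j$th component computed by this circuit is homogeneous of degree $j$ whatever values are given to the original constants.
\end{fact}

The following is needed only over $\mathbb{C}$. The \emph{weight} of an integer polynomial is the sum of the absolute values of its coefficients, and $\pi(X)$ counts the primes up to $X$.

\begin{theorem}[{B\"urgisser \cite[Chapter 4]{Bur00}}]\label{thm:grh}
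Assume GRH. Consider a finite system of integer polynomial equations in $n$ unknowns, each of degree at most $d\ge n$ and weight at most $W$, that is solvable over $\mathbb{C}$. The number of primes $p\le X$ for which it is solvable over $\F_p$ is at least $\pi(X)/d^{O(n)}-\sqrt X\log(WX)$.
\end{theorem}

\subsection{Cryptographic assumptions}

A primitive with parameter $\lambda$ is \emph{$t$-secure} if no Boolean circuit of size $t$ distinguishes it from random with advantage $1/t$ or more. It is \emph{polynomially secure} if for every $c$ it is $\lambda^c$-secure for all large $\lambda$. It is \emph{subexponentially secure} if for some $\eta\in(0,1]$ it is $2^{\lambda^\eta}$-secure for all large $\lambda$.

A \emph{pseudorandom function in $\NC^1$} is a sequence of distributions over functions $\{0,1\}^\lambda\to\{0,1\}$, each function having a De Morgan formula of size at most $\lambda^{h}$ for a fixed integer $h\ge1$. The distinguisher has oracle access to the function.

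A \emph{generator in $\NC^0$ with polynomial stretch} is a sequence of maps $G_m\colon\{0,1\}^m\to\{0,1\}^{\lceil m^{1+\gamma}\rceil}$, with parameter $m$, in which each output bit depends on at most $\Delta$ input bits. Here $\gamma>0$ and $\Delta\ge1$ are constants. Candidates originate with Goldreich \cite{Gol00}, and the subexponential version is among the assumptions of \cite{JLS21}.

\section{Simulating digit programs by lowest-order terms}\label{sec:sim}

We first define the computations that we can simulate. Fix $k,D\ge1$ and odd \emph{radices} $L_t=2\Delta_t+1\ge3$ for $t=1,\dots,T$, where $T\ge1$. Put $B_0=1$ and $B_t=L_1\cdots L_t$, and assume that $B:=B_T\le D$. Let $q=\lceil (D+1)/(B+1)\rceil$, and let
\[ V=\bigl\{\min(j(B+1),\,D-B):0\le j<q\bigr\}^k , \]
listed in a fixed order. The cubes $v+[0,B]^k$ for $v\in V$ have union $[0,D]^k$.

Given $e\in[0,D]^k$, let $v$ index the first cube that contains $e$, and put $a_T=e-v$. For $t=T,\dots,1$, write uniquely
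\[ a_t=L_ta_{t-1}+b_t,\qquad a_{t-1}\in\Z^k,\quad b_t\in[-\Delta_t,\Delta_t]^k . \]
Then $a_t\in[0,B_t]^k$ for every $t$. The \emph{address} of $e$ is $(v,a_0,b_1,\dots,b_T)$. It determines $e$.

\begin{definition}[digit program]
A \emph{digit program} of width $m$ and size $S\ge m$ consists of:
\begin{itemize}
\item start vectors $z_{v,a}\in\K^m$, for $v\in V$ and $a\in\{0,1\}^k$;
\item polynomial maps $Q_{t,b}\colon\K^m\to\K^m$, for $t\in[1,T]$ and $b\in[-\Delta_t,\Delta_t]^k$, each of degree at most $\Delta_t+1$ and circuit size at most $S$;
\item a linear form $\Gamma\colon\K^m\to\K$.
\end{itemize}
Its \emph{table} assigns to the point $e$ with address $(v,a_0,b_1,\dots,b_T)$ the value
\[ \varphi(e)=\Gamma\bigl(Q_{T,b_T}\circ\cdots\circ Q_{1,b_1}(z_{v,a_0})\bigr). \]
\end{definition}

\begin{theorem}[simulation]\label{thm:sim}
There is a function $w\colon[0,D]^k\to[0,N^3]$, depending only on $k$, $D$ and the radices, with the following property. For every digit program of size $S$, with table $\varphi$, there is a polynomial
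\[ f(\eps,x)=\sum_{e\in[0,D]^k}c_e(\eps)\,x^e,\qquad c_e\in\K[\eps],\qquad c_e\equiv\eps^{w(e)}\varphi(e)\pmod{\eps^{w(e)+1}}, \]
such that for every nonzero $\alpha\in\K$, the polynomial $f(\alpha,x)$ has circuit size at most
\begin{equation}\label{eq:cost}
 s^*=c_0\,(3q)^k\,L_{\max}^{k+2}\,S\log D .
\end{equation}
Here $L_{\max}=\max_tL_t$, and $c_0$ is an absolute constant.
\end{theorem}

\subsection{A single step}

Let $\psi=(\psi_1,\dots,\psi_m)\colon[0,E]^k\to\K^m$ be a table, and set $\psi_0\equiv1$. Let $\kappa$ be a positive integer. We say that polynomials $P_{r,j}\in\K[\eps][x]$, indexed by $r\in(\Z/3)^k$ and $j\in[0,m]$, \emph{represent $\psi$ at scale $\kappa$} if both of the following hold.
\begin{enumerate}
\item $P_{r,j}$ contains only monomials $x^a$ with $a\in[0,E]^k$ and $a\equiv r\pmod 3$.
\item For each such $a$, the coefficient of $x^a$ is congruent to $\eps^{\kappa\|a\|^2}\psi_j(a)$ modulo $\eps^{\kappa\|a\|^2+1}$.
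\end{enumerate}

\begin{lemma}[one step]\label{lem:step}
Let $L=2\Delta+1\ge3$. For $b\in[-\Delta,\Delta]^k$, let $Q_b\colon\K^m\to\K^m$ have degree at most $\Delta+1$ and size at most $S$, where $S\ge m$. Define $\psi'\colon[0,LE]^k\to\K^m$ by $\psi'(La+b)=Q_b(\psi(a))$. From a representation of $\psi$ at scale $L\kappa$, one can compute a representation of $\psi'$ at scale $\kappa$ with $O(3^kL^{k+2}S)$ further gates, using constants from $\K[\eps,\eps^{-1}]$.
\end{lemma}

\begin{proof}
Fix $b$. Define $u^1,\dots,u^L\in\Z^k$ by letting $u^\tau_i=\operatorname{sign}(b_i)$ if $\tau\le|b_i|$, and $u^\tau_i=0$ otherwise. These vectors sum to $b$, and the last $\Delta+1$ of them are zero. Every difference $u^\tau-u^{\tau'}$ lies in $\{-1,0,1\}^k$. Put
\[ \rho(b)=\sum_{\tau<\tau'}\|u^\tau-u^{\tau'}\|^2 . \]
Let $Q_{b,j}$ be the $j$th coordinate of $Q_b$, and set $Q_{b,0}=1$. Let $H_{b,j}(y_0,\dots,y_m)$ be the homogeneous polynomial of degree $\Delta+1$ that satisfies $H_{b,j}(1,y)=Q_{b,j}(y)$. Define
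\[ R_{r,b,j}=H_{b,j}(P_{r,0},\dots,P_{r,m})\cdot\prod_{\tau=1}^{\Delta}P_{r+u^\tau,\,0}. \]

This is a $\K$-linear combination of products of $L$ of the given polynomials. Expanding a product means choosing exponents $a^1,\dots,a^L\in[0,E]^k$ with $a^\tau\equiv r+u^\tau\pmod3$. The choice contributes to $x^e$ for $e=\sum_\tau a^\tau$, so $e\in[0,LE]^k$ and $e\equiv Lr+b\pmod3$. Its contribution is divisible by $\eps$ to the power
\[ L\kappa\sum_\tau\|a^\tau\|^2=\kappa\Bigl(\|e\|^2+\sum_{\tau<\tau'}\|a^\tau-a^{\tau'}\|^2\Bigr). \]
A vector in $\{-1,0,1\}^k$ is the unique shortest vector in its residue class modulo $3$. Hence $\|a^\tau-a^{\tau'}\|\ge\|u^\tau-u^{\tau'}\|$, with equality only if the two differences coincide. The exponent of $\eps$ above is therefore at least $\kappa(\|e\|^2+\rho(b))$. Equality holds exactly when there is an $a\equiv r$ with $a^\tau=a+u^\tau$ for all $\tau$. In that case $e=La+b$.

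Conversely, suppose that $e=La+b\in[0,LE]^k$ and $a\equiv r$. Then $a\in[0,E]^k$. Moreover, $b_i>0$ forces $a_i<E$, and $b_i<0$ forces $a_i>0$. So every $a+u^\tau$ lies in $[0,E]^k$, and this choice does occur. In it, all $\Delta+1$ factors that come from $H_{b,j}$ use the exponent $a$, and the other $\Delta$ factors have lowest-order coefficient $\psi_0=1$. Summing over the monomials of $H_{b,j}$ gives $H_{b,j}(1,\psi(a))=Q_{b,j}(\psi(a))$.

We conclude that the coefficient of $x^e$ in $\eps^{-\kappa\rho(b)}R_{r,b,j}$ is a polynomial in $\eps$ divisible by $\eps^{\kappa\|e\|^2}$. The quotient has constant term $Q_{b,j}(\psi(a))$ if $e=La+b$ with $a\equiv r$, and constant term zero otherwise. Each $e$ has exactly one expression $La+b$ with $b\in[-\Delta,\Delta]^k$. Hence the polynomials
\[ P'_{r',j}=\sum_{(r,b)\,:\;Lr+b\,\equiv\, r'\ (\mathrm{mod}\ 3)}\eps^{-\kappa\rho(b)}R_{r,b,j} \]
represent $\psi'$ at scale $\kappa$. There are $3^kL^k$ pairs $(r,b)$. By Fact~\ref{fact:hom}, each pair costs $O(L^2S)$ gates for all $j$ together.
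\end{proof}

\subsection{Proof of Theorem~\ref{thm:sim}}

Fix $v\in V$. The table $a\mapsto z_{v,a}$ on $\{0,1\}^k$ has a representation at scale $B$, obtained by writing out its monomials with $O(2^k(k+m))$ gates. Apply Lemma~\ref{lem:step} with $L_1,\dots,L_T$ in turn. The scale after step $t$ is $B/B_t$, so the final scale is $1$. Apply $\Gamma$ to the coordinates $j\ge1$ and sum over $r$. This gives a polynomial $g_v$ supported on $[0,B]^k$. Its coefficient at $x^a$ is divisible by $\eps^{\|a\|^2}$. When $v$ indexes the first cube containing $v+a$, the quotient has constant term $\varphi(v+a)$.

Let $\iota(v)\in[0,|V|-1]$ be the position of $v$ in the list $V$, and set
\[ f=\sum_{v\in V}\eps^{\iota(v)(kB^2+1)}\,x^v g_v . \]
For $e$ with first cube $v$, define $w(e)=\iota(v)(kB^2+1)+\|e-v\|^2$. Since $\|e-v\|^2\le kB^2$, every later cube contributes to $x^e$ only in order greater than $w(e)$. This proves the congruence for $c_e$. Also $w(e)<q^k(kB^2+1)\le N\cdot N^2$.

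After substituting $\eps=\alpha$, all powers of $\eps$ are field constants. For each $v$ we use $T\le\log D$ steps, and $O(k\log D)$ gates to compute $x^v$. Summing over the at most $q^k$ cubes gives \eqref{eq:cost}. \qed

\subsection{Passing to the initial form}

\begin{corollary}[equations vanish on tables]\label{cor:initial}
Suppose that $\cC(k,D,s)$ has a $\sigma$-equation $A$, where $\sigma\ge N$ and $s\ge s^*$. Then there is a nonzero $N$-variate polynomial $A'$ over $\F$, of degree at most $\sigma$ and size $\sigma^{O(1)}$, that vanishes on the table of every digit program of size $S$ with the given radices. Its circuit uses only the constants of the circuit for $A$, and $0,1$.
\end{corollary}

\begin{proof}
Write $A\bigl((\eps^{w(e)}y_e)_e\bigr)=\sum_j\eps^jA_j(y)$. Let $W$ be the least index with $A_W\ne0$, and put $A'=A_W$. Then $\deg A'\le\sigma$ and $W\le\sigma N^3\le\sigma^4$. Applying Fact~\ref{fact:hom} to the variable $\eps$, and then setting $\eps=1$, gives the required circuit.

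Now fix a program, and take $f$ from Theorem~\ref{thm:sim}. We have $f(\alpha,x)\in\cC(k,D,s)$ for infinitely many $\alpha$. So $A((c_e(\eps))_e)$ is the zero polynomial in $\eps$. Writing $c_e=\eps^{w(e)}(\varphi(e)+\eps\,\zeta_e(\eps))$ shows that its coefficient at $\eps^W$ is $A'(\varphi)$.
\end{proof}

\section{From equations to distinguishers}\label{sec:dist}

Throughout this section $\sigma\ge N$ and $\ell=\lceil\log\sigma\rceil+1$. Fix a linear form $\pack\colon\K^\ell\to\K$ that is injective on $\{0,1\}^\ell$, as follows. In characteristic zero its coefficients are $1,2,\dots,2^{\ell-1}$. Over a finite field $\F$ they are a basis of the extension of $\F$ of degree $\ell$.

\subsection{Evaluating an equation by a Boolean circuit}

\begin{lemma}\label{lem:bool}
Let $\F$ be admissible, and let $A'$ be as in Corollary~\ref{cor:initial}. There is a Boolean circuit of size $\sigma^{O(1)}$ on inputs $(\beta_e)_e\in(\{0,1\}^\ell)^N$ that accepts at least half of its inputs, and rejects whenever $A'((\pack\beta_e)_e)=0$.
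\end{lemma}

\begin{proof}
Over a finite field, evaluate $A'$ in the extension of degree $\ell$, and accept if the value is nonzero. Since $2^\ell\ge2\sigma$, the Schwartz--Zippel lemma gives the claim.

In characteristic zero, let $Y=[0,2^\ell-1]^N$, and fix $y^*\in Y$ with $A'(y^*)\ne0$. It suffices to find a prime $p>2^\ell$ with $\sigma^{O(1)}$ bits, and a circuit over $\F_p$ of size $\sigma^{O(1)}$ and degree at most $\sigma$, that is nonzero at $y^*$ and vanishes at every zero of $A'$ in $Y$. We then evaluate that circuit and apply the Schwartz--Zippel lemma over $\F_p$.

By Fact~\ref{fact:hom}, we can write $A'(y)=\mathcal A(\theta,y)$. Here $\theta$ lists the constants of the circuit, and $\mathcal A$ is an integer polynomial of degree at most $\sigma$ in $y$, computed by a circuit of size $\sigma_1=\sigma^{O(1)}$ with constants $0,1$. We take $\sigma_1\ge\sigma$.

Over $\Q$, the numerator of $A'(y^*)$ has $2^{O(\sigma_1)}$ bits. So only $2^{O(\sigma_1)}$ primes divide it or a denominator in $\theta$. Some prime $p$ with $2^\ell<p\le2^{O(\sigma_1)}$ does neither, and we reduce the circuit modulo $p$.

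Over $\mathbb{C}$, treat $\theta$ and a new variable $\xi$ as unknowns in the system
\[ \xi\cdot\mathcal A(\theta,y^*)=1,\qquad \mathcal A(\theta,y)=0\ \text{ for every $y\in Y$ with $A'(y)=0$.} \]
This system is solvable over $\mathbb{C}$. It has $O(\sigma_1)$ unknowns, degree $2^{O(\sigma_1)}$, and weight $2^{2^{O(\sigma_1)}}$. Apply Theorem~\ref{thm:grh} with $X=2^{C\sigma_1^2}$, for a large constant $C$. More than $2^\ell$ primes $p\le X$ admit a solution, so one of them exceeds $2^\ell$. Substituting that solution for $\theta$ gives the circuit.
\end{proof}

\subsection{Breaking a pseudorandom function}

\begin{proposition}\label{prop:prf}
Let $\F$ be admissible. For every $h$ there are constants $c_1,c_2$ such that the following holds. Suppose that $\lambda\ge c_1\log\sigma$ and that $\cC(k,D,\lambda^{c_2k})$ has a $\sigma$-equation. Then some oracle circuit of size $(\sigma\lambda)^{O(1)}$ rejects every function $\{0,1\}^\lambda\to\{0,1\}$ of formula size at most $\lambda^h$, and accepts a random function with probability at least $1/2$.
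\end{proposition}

\begin{proof}
Let $L=2\lambda^h+1$. If $D<L$ then $N\le L^k$, so for large $c_2$ the class is the whole space and has no equation. Otherwise, choose $T$ with $3^{T-1}L\le D<3^TL$, and use the radices $3,\dots,3,L$. Then $q\le3$.

An address together with an index $j\in[1,\ell]$ can be written with $O(k\log D+\log\ell)=O(\log\sigma)$ bits, using a fixed slot for each component. For large $c_1$ we have $\lambda\ge\ell$, and we can pad the encoding to a string $\langle e,j\rangle$ of length $\lambda$. These $N\ell$ strings are distinct.

Let $\Phi$ have formula size at most $\lambda^h$. Replacing $\neg y$, $y\wedge z$ and $y\vee z$ by $1-y$, $yz$ and $y+z-yz$ gives a polynomial $\widehat\Phi$ of degree at most $\lambda^h$ and size $O(\lambda^h)$. It agrees with $\Phi$ on Boolean inputs. Define a digit program of width $\lambda$ as follows.
\begin{itemize}
\item The vector $z_{v,a}$ holds the bits of $v$ and $a$ in their slots, and zeros elsewhere.
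\item For $t<T$, the affine map $Q_{t,b}$ writes the bits of $b$ into the slot for $b_t$.
\item For $j\le\ell$, the $j$th output of $Q_{T,b}$ is $\widehat\Phi$ applied to the state, after $b$ and $j$ are written into their slots. The other outputs are zero.
\item The form $\Gamma$ applies $\pack$ to the first $\ell$ coordinates.
\end{itemize}
Its size is $S=O(\lambda^{h+1})$, and its table is $\varphi(e)=\pack(\Phi\langle e,1\rangle,\dots,\Phi\langle e,\ell\rangle)$. The bound \eqref{eq:cost} is at most $c_09^kL^{k+2}S\lambda$, which is at most $\lambda^{c_2k}$ for large $c_2$.

By Corollary~\ref{cor:initial}, a single polynomial $A'$ vanishes on these tables for all $\Phi$. The distinguisher queries all strings $\langle e,j\rangle$ and runs the circuit of Lemma~\ref{lem:bool} on the answers.
\end{proof}

\subsection{Breaking a generator}

Let $L=2\Delta+1\ge3$ and $D\ge L$. Let $G$ map $m$ coordinates to $L^k$ blocks of $m$ coordinates each, where the blocks $G_b$ are indexed by $b\in[-\Delta,\Delta]^k$. Suppose that $G$ has degree at most $\Delta+1$ and size $S$. Choose $T$ with $L^T\le D<L^{T+1}$, let all radices equal $L$, and put $Q_{t,b}=G_b$. Then $q\le L$, so
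\begin{equation}\label{eq:treecost}
 s^*\le c_0(3L^2)^kL^2S\log D .
\end{equation}

Form a forest of depth $T$ whose roots are the pairs $(v,a)\in V\times\{0,1\}^k$, and in which every internal node has one child for each $b$. Distinct points $e$ have distinct addresses, so they correspond to distinct leaves. There are at most $(2qB)^k\le4^kN\le N^2$ leaves, and fewer internal nodes. List the internal nodes as $\nu_1,\dots,\nu_J$ in order of depth.

In \emph{hybrid $i$}, the roots and the children of $\nu_1,\dots,\nu_i$ receive free labels of length $m$. Every other node is labelled by applying the appropriate block $G_b$ to the label of its parent. In hybrid $0$ the leaves carry the final states of a digit program, and in hybrid $J$ all leaves are free. In hybrid $i$, the label of $\nu_i$ is free and influences no leaf. Hybrid $i-1$ is obtained from it by replacing the labels of the children of $\nu_i$ with $G$ applied to that label.

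\begin{proposition}[algebraic generators]\label{prop:alg}
Let $\F$ be algebraically closed, and let $G$ be as above. Suppose that $\cC(k,D,s)$ has a $\sigma$-equation, where $s$ is at least the right side of \eqref{eq:treecost}. Then $G$ has an annihilator of size $(\sigma S)^{O(1)}$ and degree at most $\sigma D$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the first coordinate, and take $A'$ from Corollary~\ref{cor:initial}. Treat the free labels as vectors of independent variables. Let $H_i$ be $A'$ evaluated on the first coordinates of the $N$ addressed leaves in hybrid $i$. Then $H_0$ vanishes for all start vectors, so $H_0=0$. On the other hand, $H_J$ is $A'$ with its variables renamed, so $H_J\neq0$.

Choose $i$ with $H_{i-1}=0$ and $H_i\ne0$. In $H_i$, fix all variables other than the labels of the children of $\nu_i$, keeping the polynomial nonzero. The result annihilates $G$, because $H_{i-1}=0$. Its size is at most $\sigma^{O(1)}+O(N^2S)$, and its degree is at most $\sigma(\Delta+1)^T\le\sigma D$.
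\end{proof}

\begin{proposition}[local generators]\label{prop:local}
Let $\F$ be admissible, let $(G_m)$ be a generator with locality $\Delta$ and stretch $m^{1+\gamma}$, and put $L=2\Delta+1$. There is a constant $c_3$ such that the following holds. Suppose that $m\ge\max(L^{k/\gamma},\ell)$, and that $\cC(k,D,s)$ has a $\sigma$-equation for some $s\ge c_3(3L^2)^km\log\sigma$. Then a circuit of size $(\sigma m)^{O(1)}$ distinguishes the output of $G_m$ from random with advantage at least $1/(2N^2)$.
\end{proposition}

\begin{proof}
If $D<L$, the class is the whole space and has no equation. Otherwise, keep the first $L^km\le m^{1+\gamma}$ outputs of $G_m$, and write each as a multilinear polynomial in $\Delta$ variables. Each block $G_b$ has size $O(m)$. The bound \eqref{eq:cost} involves only the size of one block, so $s\ge s^*$ for large $c_3$.

Let $\Gamma$ apply $\pack$ to the first $\ell$ coordinates, and take $A'$ from Corollary~\ref{cor:initial}. Give the free labels independent uniform values in $\{0,1\}^m$, and run the circuit of Lemma~\ref{lem:bool} on the first $\ell$ bits of each addressed leaf. It never accepts in hybrid $0$, and it accepts with probability at least $1/2$ in hybrid $J$. So the acceptance probabilities in some hybrids $i-1$ and $i$ differ by at least $1/(2N^2)$. The distinguisher places its input on the children of $\nu_i$, with the other free labels fixed by averaging, and then labels the rest of the forest and runs the circuit.
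\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{The barrier}

\begin{theorem}\label{thm:prf}
Let $\F$ be admissible, and suppose that there is a pseudorandom function in $\NC^1$.
\begin{enumerate}
\item If it is polynomially secure, then for all constants $k,c\ge1$ and $\delta>0$, and all large $D$, the class $\cC(k,D,D^\delta)$ has no $N^c$-equation.
\item If it is subexponentially secure, then there are constants $a,\sigma_0$ such that for all $k,D\ge1$ and $\sigma\ge\max(N,\sigma_0)$, the class $\cC(k,D,(\log\sigma)^{ak})$ has no $\sigma$-equation.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, apply Proposition~\ref{prop:prf} with $\sigma=N^c$ and $\lambda=\lfloor D^{\delta/(c_2k)}\rfloor$. For large $D$ we have $\lambda\ge c_1\log\sigma$. An equation would give a distinguisher of size $\poly(\lambda)$ and advantage $1/2$.

For the second part, take $\lambda=\lceil(\log\sigma)^{2/\eta}\rceil$ and $a=3c_2/\eta$. For large $\sigma$ we have $\lambda\ge c_1\log\sigma$ and $\lambda^{c_2k}\le(\log\sigma)^{ak}$. An equation would give a distinguisher of advantage $1/2$ and size $(\sigma\lambda)^{O(1)}<2^{\lambda^\eta}$.
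\end{proof}

\begin{theorem}\label{thm:prg}
Let $\F$ be admissible, and suppose that there is a generator in $\NC^0$ with polynomial stretch.
\begin{enumerate}
\item If it is polynomially secure, then for every $\delta\in(0,1)$ there is a $D_0$ with the following property. For every $c\ge1$, the class $\cC(k,D,N^\delta)$ has no $N^c$-equation whenever $D\ge D_0$ and $N$ is large enough.
\item If it is subexponentially secure, then there are constants $a,\sigma_0$ such that for all $k,D\ge1$ and $\sigma\ge\max(N,\sigma_0)$, the class $\cC(k,D,(2^k\log\sigma)^a)$ has no $\sigma$-equation.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:local}. For the first part, choose $D_0$ with $D_0^{\delta/4}\ge\max(3L^2,L^{1/\gamma})$, and take $\sigma=N^c$ and $m=\lceil N^{\delta/2}\rceil$. For large $N$ we have $m\ge\max(L^{k/\gamma},\ell)$ and
\[ c_3(3L^2)^km\log\sigma=O(N^{3\delta/4}\log N)\le N^\delta . \]
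An equation would give a distinguisher of size $\poly(m)$ and advantage $1/\poly(m)$.

For the second part, take $m=\lceil\max(L^{k/\gamma},(\log\sigma)^{2/\eta})\rceil$. Then $c_3(3L^2)^km\log\sigma\le(2^k\log\sigma)^a$ for a suitable $a$. For large $\sigma$ we have $m\ge\ell$, and both $(\sigma m)^{O(1)}$ and $2N^2$ are less than $2^{m^\eta}$. So an equation would contradict security.
\end{proof}

\begin{corollary}[total degree]\label{cor:total}
Let $\F$ be admissible. Under the hypothesis of Theorem~\ref{thm:prf}(2), there is a constant $a'$ with the following property. For every $c\ge1$, all large $d$, and all $k\le\log d/\log\log d$, the $k$-variate polynomials of total degree at most $d$ and size at most $d^{a'}$ have no $\binom{k+d}{k}^c$-equation. Under the hypothesis of Theorem~\ref{thm:prg}(2), the same holds for all $k\le\log d$.
\end{corollary}

\begin{proof}
Take $D=d$ and $\sigma=N^c\ge\binom{k+d}{k}^c$, so that $\log\sigma\le\log^3d$ for large $d$. In either case, the size bound in the relevant theorem is at most $d^{3a}$. By Fact~\ref{fact:hom}, discarding the monomials of total degree above $d$ from a member of $\cC(k,d,d^{3a})$ leaves a polynomial of size at most $d^{3a+3}$. So an equation as in the statement, with $a'=3a+3$, is a $\sigma$-equation for $\cC(k,d,d^{3a})$ that ignores some of its variables. The theorem excludes this.
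\end{proof}

\subsection{The equivalence}

A \emph{cryptographic hitting-set generator of exponent $K$} is a sequence of polynomial maps $G_\lambda\colon\F^{m}\to\F^{M}$ with three properties, where $m,M,\Delta\ge1$ may depend on $\lambda$.
\begin{itemize}
\item $G_\lambda$ has circuit size $\poly(\lambda)$ and degree at most $\Delta$.
\item $M\ge(2\Delta+1)^Km$.
\item For every $c$ and all large $\lambda$, the map $G_\lambda$ has no annihilator of size and degree at most $\lambda^c$.
\end{itemize}

\begin{theorem}\label{thm:equiv}
Over an algebraically closed field, the following are equivalent.
\begin{enumerate}
\item For all constants $k,c\ge1$ and $\delta>0$, and all large $D$, the class $\cC(k,D,D^\delta)$ has no $N^c$-equation.
\item For every integer $K\ge1$ there is a cryptographic hitting-set generator of exponent $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(2) implies (1).} Fix $k$, $c$ and $\delta$, where we may assume $\delta\le1$. Take a generator of exponent $k$ and size $S\le\lambda^g$. Put $L=2\Delta+1$ and keep $L^km$ of its outputs. Since $3\le L$ and $L^k\le S$, the right side of \eqref{eq:treecost} is at most $c_0S^6\log D$. For $\lambda=\lfloor D^{\delta/(7g)}\rfloor$ and large $D$, this is at most $D^\delta$, and $L\le D$. By Proposition~\ref{prop:alg}, equations for infinitely many $D$ would give annihilators of size and degree $\poly(\lambda)$ for infinitely many $\lambda$.

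\emph{(1) implies (2).} We use a universal circuit in the manner of \cite{Raz10}. Let $k=K+6$, $s=D=\lambda$ and $d=kD$. For $i\in[1,s]$ and $j\in[2,d]$, define
\[ g_{1,i}=\sum_{l=1}^k\theta_{i,l}\,x_l,\qquad g_{j,i}=\sum_{j'=1}^{j-1}\ \sum_{i',i''=1}^{s}\theta_{j,i,j',i',i''}\;g_{j',i'}\,g_{j-j',i''}, \]
and put $U=\theta_0+\sum_{j=1}^d g_{j,s}$. There are $m=O(D^5)$ parameters $\theta$. By induction, $g_{j,i}$ has degree at most $2j-1$ in them.

Every $f\in\cC(k,D,s)$ is a specialization of $U$. To see this, number the gates of its circuit so that the output is gate $s$, and choose the parameters so that $g_{j,i}$ is the degree-$j$ component of gate $i$. This is possible because, for $j\ge2$, that component is a linear combination of products of two components of positive degree, as an induction over the gates shows.

Let $G_\lambda$ send $\theta$ to the coefficients of $U$ indexed by $[0,D]^k$. Computing with dense coefficient vectors gives it a circuit of size $D^{O(k)}$. Its degree is at most $\Delta=2kD$, and $(2\Delta+1)^Km=O(D^{K+5})\le N$ for large $D$. Every annihilator of $G_\lambda$ vanishes on $\cC(k,D,D)$, so (1) gives the required security.
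\end{proof}

\begin{corollary}\label{cor:tensor}
Let $\F$ be algebraically closed. Suppose that for some constants $\delta>0$ and $c$, the class $\cC(1,D,D^\delta)$ has a $D^c$-equation for infinitely many $D$. Then for infinitely many $n$, some nonzero polynomial of size and degree $\poly(n)$ vanishes on all $n\times n\times n$ tensors of rank at most $n^2/15$.
\end{corollary}

\begin{proof}
Let $r=\lfloor n^2/15\rfloor$. The map that sums $r$ rank-one tensors has degree $3$, size $O(n^5)$, $m=3nr$ inputs, and $n^3\ge5m$ outputs. Keep $5m$ of the outputs, and apply Proposition~\ref{prop:alg} with $k=1$, $\Delta=2$ and $n=\lfloor D^{\delta/6}\rfloor$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{problem}
Prove a barrier for $k$-variate polynomials of degree $k$ and size $\poly(k)$, or for multilinear polynomials of size $2^{o(k)}$.
\end{problem}

Our method spends $2^{\Theta(k)}$ gates on the residue classes of exponents, and we do not know how to avoid this.

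\begin{problem}
Base the constant-variate barrier on arbitrary one-way functions, or on the hardness of the permanent.
\end{problem}

By Theorem~\ref{thm:equiv}, this amounts to constructing low-degree cryptographic hitting-set generators of large stretch from those assumptions.

\begin{problem}
Extend the barrier to equations of polynomial size and exponential degree.
\end{problem}

The degree bound is what lets us extract the initial form efficiently in Corollary~\ref{cor:initial}.

\end{document}
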